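\documentstyle[12pt,amstex]{article}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{{\Bbb R}}
\newcommand{\Q}{{\Bbb Q}}
\newcommand{\Z}{{\Bbb Z}}
\newcommand{\V}{{\cal V}}
\newcommand{\Aff}{{\cal A}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A note on tiling polygons with squares.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that deciding whether a simple rectilinear polygon can be tiled
with squares is equivalent to Hilbert's tenth problem over the rationals.
\end{abstract}

\section{Introduction}
Dehn \cite{Dehn} proved in 1903 that a rectangle can be tiled with finitely
many squares exactly when the ratio of its sides is rational. Which
rectilinear polygons can be tiled with squares?

For rectangles with an integer side, the subject of Wagon's paper \cite{Wag},
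the step from rectangles to polygons was taken by Kenyon \cite{K}. He used
Conway's tiling group to decide the tileability of any simple rectilinear
polygon. For squares only partial answers have been found. Kenyon
\cite{Ksq,Kdir} gave obstructions and treated hexagons. Keating and King
\cite{KeKi} studied signed tilings. Prasolov and Skopenkov \cite{PS} gave a
criterion for generic polygons, using the inverse problem for electrical
networks. As far as we know, the general case was left open.

We show that the general case contains all Diophantine equations over $\Q$.

\begin{thm}\label{main}
{\bf (a)} There is an algorithm which, given a polynomial $f$ with rational
coefficients in any number of variables, constructs a simple rectilinear
polygon that can be tiled with squares if and only if $f$ has a rational zero.
The coordinates of the polygon are rational combinations of square roots of
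primes, and each horizontal line which meets it does so in an interval.

{\bf (b)} There is an algorithm which, given a simple rectilinear polygon with
algebraic coordinates, constructs a polynomial that has a rational zero if and
only if the polygon can be tiled with squares.
\end{thm}

So square-tileability is decidable if and only if Hilbert's tenth problem over
$\Q$ is. If squares are replaced by rectangles whose side ratio lies in
$\Q(\pi)$, the same proof gives unconditional undecidability
(Corollary \ref{undec}).

Part (b) follows quickly from known facts, and the work is in part (a).
We use the correspondence of Brooks, Smith, Stone and Tutte \cite{BSST} between
tilings and networks. A polygon prescribes the response matrix of a planar
network on a subspace. For a generic polygon this subspace is everything, and
the matrix is determined. We choose a subspace which forces the network to have
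many narrow necks but leaves the potentials on the necks unknown. These
potentials must satisfy a list of collinearity conditions, and such conditions
can express any equation.

Besides the theory of planar networks \cite{CdV,CGV,CIM}, we borrow
sign variation from Gantmacher and Krein \cite{GK} and barycentric drawings
from Tutte \cite{Tut}. Writing arithmetic as collinearity is an old idea, going
back to von Staudt and used in Mn\"ev's universality theorem \cite{Mn}.

\section{The network of a tiling}
Fix a field $F\subset\R$ such that $\sqrt2\notin F$ and $\R$ has infinite
dimension over $F$. An {\bf $F$-tiling} is a finite tiling by axis-parallel
rectangles whose side ratios lie in $F$. Until Section \ref{gen} the reader may
take $F=\Q$. A polygon has a $\Q$-tiling exactly when it can be tiled with
squares.

An {\bf $F$-network} is a finite graph drawn in a disk, with positive
conductances in $F$ and with $n$ vertices on the boundary circle, called
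{\bf nodes}. Every component is assumed to contain a node. The {\bf response
matrix} $\Lambda$ takes potentials at the nodes to the currents entering there,
the potential being harmonic at the other vertices. It is symmetric and
positive semidefinite. Its entries are in $F$, its off-diagonal entries are
$\le0$, and its row sums are zero. We identify a symmetric matrix with its
quadratic form, so that $\Lambda(v)$ is the least energy of an extension of $v$.

A {\bf circular minor} is a determinant $\det(-\Lambda_{p_iq_j})$, where
$p_1,\dots,p_r,q_r,\dots,q_1$ are distinct nodes in cyclic order. Call a
symmetric matrix {\bf strict} if its row sums are zero and all its circular
minors are positive. We use the following results \cite{CdV,CGV,CIM}.
\begin{itemize}
\item[(N1)] The circular minors of a response matrix are nonnegative. Such a
minor is positive if and only if there are disjoint paths from $p_i$ to $q_i$,
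$1\le i\le r$, passing through no other nodes.
\item[(N2)] Every strict matrix with entries in $F$ is the response matrix of
an $F$-network. (The conductances are recovered from the matrix by rational
operations.) Strict rational matrices exist in every size, for instance those
of well-connected graphs with unit conductances.
\item[(N3)] Every $F$-network has the same response matrix as an $F$-network
with at most $n(n-1)/2$ edges. (It is obtained by deleting loops and pendant
edges and by series, parallel and $Y$--$\Delta$ moves.)
\end{itemize}

Let $R$ be a simple rectilinear polygon. Number its horizontal sides
$1,\dots,n$ counterclockwise. Let $h_a$ be the height of side $a$, and let
$\ell_a$ be its length, with a plus sign if $R$ lies below it and a minus sign
otherwise. The next lemma is the standard dictionary
\cite{BSST,Kdir,PS}.

\begin{lemma}\label{dict}
If some $F$-network has $\Lambda h=\ell$, then $R$ has an $F$-tiling.
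The converse holds for any $F$-tiling in which no horizontal segment made of
tile edges contains two sides of $R$. In particular it holds when the $h_a$ are
distinct.
\end{lemma}

\noindent{\bf Proof.} Given such a tiling, take a vertex for each maximal
horizontal segment. Take an edge for each tile, with conductance equal to
width over height. The segments containing the sides of $R$ are the nodes. With
height as potential, the current through a tile is its width, so
$\Lambda h=\ell$.

Now let a network be given, and let $u$ be the harmonic extension of $h$.
Attach to node $a$ a ray from infinity carrying current $\ell_a$ inward. The
flow is then divergence-free. So there is a function $X$ on the faces such that
the flow along each oriented edge or ray is $X({\rm left})-X({\rm right})$.
After adding a constant, the values of $X$ on the two sides of ray $a$ are the
abscissas of the ends of side $a$. To an edge oriented from $w$ to $w'$ with
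$u(w)>u(w')$, assign the rectangle
$$[X({\rm right}),X({\rm left})]\times[u(w'),u(w)].$$
Its side ratio is the conductance of the edge.

Fix a height $t$ which is not a value of $u$. At each vertex, the signed
intervals from $X({\rm right})$ to $X({\rm left})$ of the outgoing edges and ray
add up to zero. Sum this over the vertices with $u>t$. It follows that, for
almost every $x$, the number of rectangles containing $(x,t)$ is the signed
number of sides of $R$ directly above $(x,t)$. This is $1$ inside $R$ and $0$
outside.
\hfill{$\Box$}
\medskip

The second lemma forces the necks. It is a form of the variation diminishing
property \cite{GK}, and is the only way planarity will constrain an unknown
network.

\begin{lemma}\label{neck}
Let $\Lambda$ be a response matrix and $A$ an arc of consecutive nodes. Let $T$
be the space of vectors $t$ supported on $A$ for which $\Lambda t$ is also
supported on $A$. Suppose $T$ contains a vector $b$ which has no zero on $A$
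and changes sign $r$ times along $A$. Then $T$ has codimension at most $r$ in
$F^A$.
\end{lemma}

\noindent{\bf Proof.} The space $T$ is the kernel of the block of $-\Lambda$
with columns in $A$ and rows outside $A$. By (N1), all minors of this block are
nonnegative when its rows are suitably ordered. Suppose it has $r+1$ independent
rows, forming a matrix $M$.

For $0<\delta<1$ the matrix $G=(\delta^{(i-j)^2})$ has all its minors positive,
and it tends to the identity as $\delta\to0$. By the Cauchy--Binet formula, all
maximal minors of $MG$ are positive. The vector $b'=G^{-1}b$ is in the kernel of
$MG$, and for small $\delta$ it has the same signs as $b$. Within each of its
$r+1$ runs of constant sign, add up the columns of $MG$ with weights $|b'_a|$.
The resulting square matrix kills $(1,-1,1,\dots)$. But its determinant is a
positive combination of maximal minors of $MG$, a contradiction.
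\hfill{$\Box$}

\section{The construction}\label{constr}
Let $f$ be a nonconstant polynomial over $F$. We construct a subspace $\V$ and a
symmetric matrix $L$, and from these a polygon. The construction involves a
small rational number $\eps$. We first do everything at $\eps=0$, where the
polygon degenerates to a rectangle.
\medskip

\noindent{\bf The equations.}
Let $\bar f(x,t)$ be the homogenization of $f(x)$, and consider
\begin{equation}
\bar f(x,t)=0,\qquad t^2+2t'^2=y_1^2,\qquad y_1=\eps.\label{sys}
\end{equation}
Introduce new variables for the monomials, building them one factor at a time,
and call all the variables $y=(y_1,\dots,y_k)$. Then (\ref{sys}) becomes a system
\begin{equation}
\alpha_j(y)\beta_j(y)=\gamma_j(y),\qquad 5\le j\le p.\label{sys2}
\end{equation}
For $j<p$ the $\alpha_j,\beta_j,\gamma_j$ are linear forms without constant term;
a linear equation has $\alpha_j=\beta_j=0$. The last equation has
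$\alpha_p=\beta_p=0$ and $\gamma_p=y_1-\eps$. We also put $\alpha_j=0$ for
$1\le j\le4$.

\begin{lemma}\label{eq}
Let $0<\eps\le1$ be rational. If (\ref{sys2}) has a solution in $F$, then $f$ has
a zero in $F$. If $f$ has a zero in $F$, then (\ref{sys2}) has a solution in $F$
with all $|y_i|\le\eps$.
\end{lemma}

\noindent{\bf Proof.} In a solution $t\ne0$, because $\sqrt2\notin F$. So $x/t$ is
a zero of $f$. Conversely let $f(x)=0$. Rational points are dense on the ellipse
$t^2+2t'^2=1$, so we can choose one with $t\neq0$ and all $|tx_i|\le1$. Multiply
$(tx,t,t',1)$ by $\eps$. The remaining variables are monomials in these.
\hfill{$\Box$}
\medskip

This use of an anisotropic form to exclude points at infinity is a standard
device.
\medskip

\noindent{\bf The fan.}
Take the points $w_i=(i,i^2)$ for $0\le i\le 2p+1$, and a point $o=(0,-m)$. Choose
the integer $m$ so large that each $w_i$, $1\le i\le2p$, lies inside the triangle
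$w_{i-1}w_{i+1}o$. The {\bf fan} consists of the path $w_0w_1\dots w_{2p+1}$ and
the edges $ow_i$ for $1\le i\le2p$. Put
$$O_0=\{w_0,o,w_{2p+1}\},\qquad O_j=\{w_{2j-1},w_{2j}\}\quad(1\le j\le p),$$
and $r_j=|O_j|$.

Give $w_0w_1$ conductance $1$. The other conductances are determined in
succession, and are positive, if we require each $w_i$, $1\le i\le2p$, to be the
weighted mean of its three neighbors. Then every affine function on the plane is
harmonic on the fan away from $O_0$. For $j\ge1$ let $Z_j$ be the energy of the
edge $O_j$, a quadratic form on $F^{O_j}$. Let $-Z_0$ be the response matrix of
the fan with nodes $O_0$.

Let $\Aff$ be the three-dimensional space of affine functions of a point
$w=(X,Y)\in F^2$. The element
$$a_j=Y-(4j-1)X+2j(2j-1)$$
of $\Aff$ vanishes on $O_j$. Any three of $a_1,\dots,a_p$ are linearly
independent, by Vandermonde's determinant.

Let $U$ be the space of affine functions of $y$. Let $E=\Aff\otimes U$, the space
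of functions $z(w,y)$ which are affine in $w$ and in $y$ separately. Define
subspaces of $E$ by $N_0=0$ and
$$N_j=a_jU\quad(1\le j\le4),\qquad
N_j={\rm span}(a_j+\alpha_j,\ a_j\beta_j+\gamma_j)\quad(5\le j\le p).$$
If $y$ solves (\ref{sys2}), then for $j\geq1$
\begin{equation}
z(w,y)=0\quad\mbox{whenever }z\in N_j\mbox{ and }a_j(w)+\alpha_j(y)=0.
\label{vanish}
\end{equation}
For now $\eps=0$, so that $y=0$ is a solution.
\medskip

\noindent{\bf The leaves.}
For $0\le j\le p$ let $A_j$ be a set of $\dim(E/N_j)+1$ new nodes. Evaluation at
$y=0$, $w\in O_j$ maps $E/N_j$ onto $F^{O_j}$, so $|A_j|\ge r_j+1$. Let
{\bf leaf} $j$ be a network whose nodes form two arcs $A_j$ and $O_j$, and whose
response matrix $Q_j$ is strict. For $j\ge1$, scale it so that its response on
$O_j$ is $Z_j$ when no current enters at $A_j$.

Replace each edge $O_j$ of the fan by leaf $j$, on the side of the path away from
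$o$. Attach leaf $0$ along $O_0$ on the other side. This gives a planar network
$G_0$. Its nodes, in counterclockwise order, are $A_1,\dots,A_p,A_0$. For a vector
$v$ on these nodes we write $v_j$ for its restriction to $A_j$.

For $v\in F^{A_j}$ and $u\in F^{O_j}$ write
$Q_j(v,u)=K(v)-2\langle Bv,u\rangle+C(u)$. Here $K$ and $C$ are positive definite,
and the maximal minors of $B$ are nonzero and of one sign. The matrix $S_j=C-Z_j$ is
positive definite. For $j=0$ this is clear, and for $j\ge1$ it equals $BK^{-1}B^T$.
Completing the square, with $\phi_j=S_j^{-1}B$, we get
\begin{equation}
Q_j(v,u)=L_j^0(v)+Z_j(u)+S_j(u-\phi_jv).\label{square}
\end{equation}
The map $\phi_j$ is onto, $\phi_j1=1$, and $L_j^01=0$.

The matrix $L_0^0$ is the response of leaf $0$ joined to the fan, so its kernel
consists of the constants. For $j\ge1$ we have
$$Q_j(v,u)-Z_j(u)=K(v-K^{-1}B^Tu).$$
Hence $L_j^0$ is positive semidefinite with a two-dimensional kernel. This kernel
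consists of the potentials $v=K^{-1}B^Tu$ taken by $A_j$ when no current enters
there, and these satisfy $\phi_jv=u$.

Finally cut $A_j$ into $r_j+1$ nonempty consecutive runs, and add up the columns
of $B$ within each run. The resulting $r_j\times(r_j+1)$ matrix has maximal minors
of one strict sign, so its kernel is spanned by an alternating vector with no
zeros. This gives a vector $b_j\in\ker\phi_j$ which has no zero on $A_j$ and
changes sign $r_j$ times.
\medskip

\noindent{\bf A rectangle.}
Call the first and last nodes of $A_0$ the north and south poles, $\sf N$ and
$\sf S$. Send a unit current through $G_0$ from $\sf N$ to $\sf S$. Let $\ell^*$
be the vector of currents at the nodes, $v^*$ the potentials there, and $u^*$ the
potentials on the fan.

We claim that $v^*$ increases strictly along both arcs from $\sf S$ to $\sf N$.
Let $a,a'$ be consecutive nodes on one of these arcs, with $a$ nearer to $\sf S$.
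By Kirchhoff's formula, $v^*(a')-v^*(a)$ is a positive multiple of $W-W'$. Here
$W$ is the weight of the spanning forests with two trees, one containing ${\sf S},a$
and the other ${\sf N},a'$, and $W'$ is the same with $a,a'$ exchanged. Planarity
gives $W'=0$. Applying (N1) in the leaves, and following the path of the fan between
them, we find disjoint paths from $\sf S$ to $a$ and from $a'$ to $\sf N$. So $W>0$.

Since the leaves $j\ge1$ act here as the edges they replaced, we have
$$\phi_jv_j^*=u^*|_{O_j},\qquad L_j^0v_j^*=\ell_j^*\qquad(0\le j\le p).$$
For $j\ge1$ the vectors $1$ and $v_j^*$ span $\ker L_j^0$, and $\phi_j$ maps them to
a basis of $F^{O_j}$.

Call a pair of real vectors $(h,\ell)$ {\bf admissible} if $h$ increases strictly
along both arcs from $\sf S$ to $\sf N$, and $\sum|\ell_a-\ell_a^*|<\frac12$. This
is an open condition, satisfied by $(v^*,\ell^*)$. Suppose in addition that
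$\sum\ell_a=0$ and that no $\ell_a$ is zero. Then $(h,\ell)$ describes a simple
rectilinear polygon. Indeed its top and bottom sides are $\sf N$ and $\sf S$, and
they are joined by two vertically monotone paths which lie in the disjoint strips
$|x|<\frac12$ and $|x+1|<\frac12$.
\medskip

\noindent{\bf The subspace.}
We choose linear maps $\sigma_j:F^{A_j}\to E$, $0\le j\le p$, such that
\begin{itemize}
\item[(i)] the induced map to $E/N_j$ is onto, with kernel $Fb_j$;
\item[(ii)] $(\sigma_jv)(w,0)=(\phi_jv)(w)$ for $w\in O_j$;
\item[(iii)] $\sigma_j1=1$ and $\sigma_jv_j^*=\sigma_0v_0^*$.
\end{itemize}
To do so let $E_j\supset N_j$ consist of the $z\in E$ with $z(w,0)=0$ for $w\in O_j$.
Then
$$\dim(E_j/N_j)=|A_j|-1-r_j=\dim\ker\phi_j-1.$$
Define $\sigma_j$ on $\ker\phi_j$ to be any map into $E_j$ which induces a surjection
onto $E_j/N_j$ with kernel $Fb_j$.

For $j=0$, take a complement of $\ker\phi_0$ containing $1$, and on it let $\sigma_0v$
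be the element of $\Aff$ with values $\phi_0v$ on $O_0$. The function
$z^*=\sigma_0v_0^*$ satisfies $z^*(w,0)=u^*(w)$ on the whole fan, since both sides are
harmonic and agree on $O_0$. For $j\ge1$, use the complement spanned by $1$ and
$v_j^*$, and send these to $1$ and $z^*$. Then (i)--(iii) hold.

Now let $\eps>0$. Let $g$ be the automorphism of $E$ which substitutes $y_1-\eps$ for
$y_1$. It carries the old space $N_p$ to the new one, and no other $N_j$ depends on
$\eps$. Replace $\sigma_p$ by $g\sigma_p$. Property (i) and the identity $\sigma_j1=1$
still hold. Define
$$\V=\{v:\ \sigma_jv_j-\sigma_0v_0\in N_j\mbox{ for }1\le j\le p\}.$$
This space contains $1$ and each $b_j$ (extended by zero), and by (i) it projects onto
each $F^{A_j}$. It also contains a vector which tends to $v^*$ as $\eps\to0$. To see
this, keep $v_j^*$ for $j<p$, and correct $v_p^*$ by applying a fixed right inverse of
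the old map in (i) to $g^{-1}z^*-z^*$.

For $j\ge1$ let $\lambda_j(v)$ be the last coordinate of $v\in F^{A_j}$ minus the first.
Let $L$ be the block diagonal matrix with blocks
$$L_0=L_0^0,\qquad L_j=L_j^0-\eps\lambda_j^2\quad(j\ge1).$$
Since $\lambda_j(v_j^*)>0$, we have $L_j(v_j^*)<0$ for $j\ge1$. Moreover the kernel of
$L_j$ consists of the constants. For if $L_jv=0$, then pairing with $v_j^*$ gives
$\lambda_j(v)=0$. So $v$ lies in $\ker L_j^0$, and is constant.
\medskip

\noindent{\bf The choice of $\eps$.}
For a small vector $y$, move both points of each $O_j$, $j\ge1$, down by $\alpha_j(y)$.
Leave $O_0$ fixed, and write $w^y$ for the new position of a vertex $w$. Recompute the
conductances of the fan for these positions, and let $Z_j^y$ be the new forms. Put
$$(\phi_j^yv)(w)=(\sigma_jv)(w^y,y)\qquad(w\in O_j),$$
\begin{equation}
Q_j^y(v,u)=L_j(v)+Z_j^y(u)+S_j(u-\phi_j^yv).\label{newleaf}
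\end{equation}
The matrix $Q_j^y$ has zero row sums. By (ii) and (\ref{square}) it tends to $Q_j$ as
$(\eps,y)\to0$. We can therefore fix a rational $\eps\in(0,1]$ such that:
\begin{enumerate}
\item whenever all $|y_i|\le\eps$, the fan has positive conductances and every $Q_j^y$
is strict;
\item $(v,Lv)$ is admissible for the vector $v\in\V$ near $v^*$ found above.
\end{enumerate}

\noindent{\bf The polygon.}
Take a basis $v^1,\dots,v^d$ of $\V$. Choose real numbers $\theta_1,\dots,\theta_d$,
linearly independent over $F$, such that
$$h=\sum\theta_iv^i,\qquad \ell=Lh$$
is an admissible pair. This is possible because admissibility is an open condition and
the $\theta_i$ can be rescaled by rationals.

No nonzero $F$-linear functional on $\V$ vanishes at $h$. Since $\V$ projects onto each
$F^{A_j}$ and no row of $L$ is zero, no $\ell_a$ is zero. The heights $h_a$ are distinct:
two nodes in the same $A_j$ are separated by the projection property, and nodes in
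different $A_j$ by one of the vectors $b_j$. Also $\sum\ell_a=0$. So $(h,\ell)$ describes
a simple rectilinear polygon $R_f$.

By Lemma \ref{dict} and the independence of the $\theta_i$,
\begin{equation}
\mbox{$R_f$ has an $F$-tiling}\iff
\mbox{some $F$-network has $\Lambda=L$ on $\V$.}\label{crit}
\end{equation}

\section{Tilings and solutions}
\begin{lemma}\label{compl}
If $f$ has a zero in $F$, then $R_f$ has an $F$-tiling.
\end{lemma}

\noindent{\bf Proof.} By Lemma \ref{eq}, take a solution $y$ of (\ref{sys2}) with all
$|y_i|\le\eps$. By (N2), each $Q_j^y$ is the response matrix of an $F$-network. Assemble
these networks and the moved fan in the same way as $G_0$.

Give the nodes potentials $v$ and the vertices of the fan potentials $u$, and extend
harmonically into the leaves. By (\ref{newleaf}) the total energy is
\begin{equation}
L(v)+\sum_{j=0}^pS_j(u|_{O_j}-\phi_j^yv_j)+
\Big[{\cal E}(u)+Z_0^y(u|_{O_0})\Big],\label{energy}
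\end{equation}
where ${\cal E}$ is the energy of the whole moved fan. (The terms $Z_j^y$, $j\ge1$,
restore the edges which were replaced.) The bracket is nonnegative, and it vanishes when
$u$ is harmonic on the fan away from $O_0$.

Let $v\in\V$, and put $u(w)=(\sigma_0v_0)(w^y,y)$. This is an affine function of $w^y$,
so the bracket vanishes. For $j\geq1$ and $w\in O_j$ we have $a_j(w^y)+\alpha_j(y)=0$. So
(\ref{vanish}) and the definition of $\V$ give $u|_{O_j}=\phi_j^yv_j$. For $j=0$ this
holds by definition. Thus every term of (\ref{energy}) after the first is a nonnegative
quadratic form which vanishes at $(v,u)$, and so has zero gradient there. Therefore $u$
gives the harmonic extension of $v$, and the currents at the nodes are $Lv$. Now apply
(\ref{crit}).
\hfill{$\Box$}
\medskip

For the other direction we must consider an arbitrary network. The idea is that each
block $L_j$, $j\ge1$, has a direction of negative energy, which can only be paid for
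through the neck of $A_0$.

\begin{lemma}\label{state}
Suppose some $F$-network has $\Lambda=L$ on $\V$. Then there is a linear map $s$ from $E$
onto a three-dimensional space over $F$, with $s(1)\ne0$ and $\dim s(N_j)\le1$ for all
$j$.
\end{lemma}

\noindent{\bf Proof.} Put $D=\Lambda-L$, a symmetric matrix which kills $\V$. Let
$T_j\subset F^{A_j}$ be the space of Lemma \ref{neck} for the arc $A_j$. Since
$b_j\in\V$ and $L$ is block diagonal, $b_j\in T_j$. So $T_j$ has codimension at most
$r_j$.

If $t\in T_j$, then $Dt$ is supported on $A_j$ and orthogonal to $\V$. As $\V$ projects
onto $F^{A_j}$, we get $Dt=0$. Thus $\ker D$ contains $\V$ and all the $T_j$.

Let $j\ge1$. The constant vector on $A_j$ is not in $T_j$. Otherwise, since the
off-diagonal entries of $\Lambda$ have one sign, all entries joining $A_j$ to other nodes
would vanish. Then $T_j=F^{A_j}$ and $L_j$ would be a block of $\Lambda$, contradicting
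$L_j(v_j^*)<0$.

On $T_j$ the form $L_j$ agrees with $\Lambda$, so it is nonnegative. If $L_j(t)=0$ with
$t\in T_j$, then $\Lambda t=0$, hence $L_jt=0$. So $t$ is constant, and therefore zero.
Thus $L_j$ is positive definite on $T_j$, and
$$F^{A_j}=T_j\oplus M_j,$$
where $M_j$ is the $L_j$-orthogonal complement. The space $M_j$ has dimension at most $2$.
It contains the constants, and it must contain a vector of negative energy. Hence
$\dim M_j=2$, and on $M_j$ the form $L_j$ is $\le0$ and vanishes only on constants.

We claim that
\begin{equation}
q\in\ker D,\quad q_0=0\qquad\Longrightarrow\qquad q_j\in T_j\mbox{ for all }j.
\label{claim}
\end{equation}
Subtracting elements of the $T_j$, we may assume $q_j\in M_j$ for $j\ge1$. Then
$$0\le\Lambda(q)=\sum_{j\ge1}L_j(q_j)\le0.$$
So each $q_j$ is constant and $\Lambda q=0$. This already proves the weaker form of
(\ref{claim}) with $T_j+F1$ in place of $T_j$.

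Suppose that the reduced vector $q$ is not zero. Changing sign, we may assume its maximum
is positive. The nodes where the maximum is attained form a union $A'$ of sets $A_j$ with
$j\ge1$. For $a\in A'$,
$$0=(\Lambda q)_a=\sum_{a'\neq a}(-\Lambda_{aa'})(q_a-q_{a'}),$$
so $\Lambda_{aa'}=0$ for all $a'\notin A'$. Hence $D$ has no entries joining $A'$ to its
complement. The restriction to $A'$ of any $v\in\V$ is then in $\ker D$. By the weaker form
of (\ref{claim}), $v_j\in T_j+F1$ whenever $A_j\subset A'$. This is a proper subspace of
$F^{A_j}$, contradicting the fact that $\V$ projects onto $F^{A_j}$. So $q=0$, and
(\ref{claim}) is proved.

Define $s:E\to F^{A_0}/T_0$ by $s(\sigma_0v_0)=v_0\bmod T_0$. This makes sense because
$\sigma_0$ is onto and its kernel $Fb_0$ lies in $T_0$. The image of $s$ has dimension at
most $3$. If $v\in\V$ and $v_0\in T_0$, then (\ref{claim}) applied to $v-v_0$ gives
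$v_j\in T_j$. So for each $j\ge1$ there is a linear map
$$\psi_j:s(E)\to F^{A_j}/T_j,\qquad \psi_j(v_0\bmod T_0)=v_j\bmod T_j\quad(v\in\V),$$
and it maps onto this two-dimensional space.

For $z\in N_j$ there is a vector $v\in\V$ with $\sigma_0v_0=z$ and $v_j=0$. Therefore
$s(N_j)\subset\ker\psi_j$, and $\dim s(N_j)\le\dim s(E)-2\le1$. Taking $v=1$ shows that
$\psi_j(s(1))\ne0$, so $s(1)\ne0$. Finally $E=N_1+N_2+N_3$, so some $s(N_j)$ is nonzero.
This forces $\dim s(E)=3$.
\hfill{$\Box$}

\begin{lemma}\label{sound}
If $R_f$ has an $F$-tiling, then $f$ has a zero in $F$.
\end{lemma}

\noindent{\bf Proof.} By (\ref{crit}) we have the map $s$ of Lemma \ref{state}. The spaces
$s(N_1),s(N_2),s(N_3)$ span its image, so they are independent lines. Thus
$$s(a_ju)=\xi_j(u)m_j\qquad(j=1,2,3,\ u\in U),$$
where $m_1,m_2,m_3$ is a basis and the $\xi_j$ are nonzero linear functionals on $U$.

The function $a_4$ is a combination of $a_1,a_2,a_3$ with no zero coefficient, and
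$s(a_4U)$ has dimension at most $1$. So the $\xi_j$ are proportional. It follows that
$s(au)=\xi(u)\iota(a)$ for all $a\in\Aff$ and $u\in U$, where $\xi$ is a functional and
$\iota$ is an isomorphism. Since $s(1)\ne0$, we may normalize $\xi(1)=1$. Then $\xi$ is
evaluation at a point $y\in F^k$.

For $j\ge5$, the condition $\dim s(N_j)\le1$ now says that
$$a_j+\alpha_j(y)\qquad\mbox{and}\qquad\beta_j(y)a_j+\gamma_j(y)$$
are linearly dependent in $\Aff$. As $a_j$ and $1$ are independent, this means
$\alpha_j(y)\beta_j(y)=\gamma_j(y)$. So $y$ solves (\ref{sys2}), and Lemma \ref{eq} applies.
\hfill{$\Box$}
\medskip

\noindent{\bf Proof of Theorem \ref{main}(a).} Constant polynomials are trivial. Otherwise
take $F=\Q$ and apply Lemmas \ref{compl} and \ref{sound} to $R_f$.

The construction is effective. Before the choice of $\eps$ it consists of linear algebra.
The conditions on $\eps$ are finitely many strict inequalities between explicit rational
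functions of $(\eps,y)$, and these inequalities hold at the origin. So a suitable $\eps$ can
be computed. For $\theta_i$ take a rational multiple of the square root of the $i$th prime.
\hfill{$\Box$}

\section{The converse}
\noindent{\bf Proof of Theorem \ref{main}(b).}
If a horizontal segment made of tile edges contains two sides of $R$, then it contains a
horizontal chord between two vertices of $R$. This chord cuts $R$ into two tiled polygons.
So by Lemma \ref{dict}, $R$ can be tiled with squares if and only if one of the following holds:
some $\Q$-network has $\Lambda h=\ell$, or some such chord cuts $R$ into two polygons which
can both be tiled with squares. There are finitely many chords, so this recursion unfolds into
a finite combination, by ``and'' and ``or'', of conditions of the first kind.

Consider one such condition. By (N3) there are only finitely many graphs to try. Expand $h$
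and $\ell$ in a $\Q$-basis of the span of their coordinates. For a given graph we ask for
positive rational conductances and, for each basis element, rational potentials which satisfy
Kirchhoff's equations with the corresponding components of $h$ and $\ell$.

A rational number is positive exactly when it is invertible and a sum of four rational
squares. Conjunctions and disjunctions of equations become single equations by taking sums of
squares and products. This gives the required polynomial.
\hfill{$\Box$}

\section{Generalization}\label{gen}
Lemmas \ref{compl} and \ref{sound} were proved over $F$, so we have the following.

\begin{thm}\label{field}
Let $F\subset\R$ be a field such that $\sqrt2\notin F$ and $\R$ has infinite dimension over $F$.
For each nonconstant polynomial $f$ over $F$, the polygon $R_f$ has an $F$-tiling if and only if
$f$ has a zero in $F$.
\end{thm}

\begin{cor}\label{undec}
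There is no algorithm to decide whether a simple rectilinear polygon can be tiled with
rectangles whose side ratios lie in $\Q(\pi)$. Here the coordinates are given as
$\Q(\pi)$-linear combinations of square roots of primes.
\end{cor}

\noindent{\bf Proof.} Denef \cite{Den} proved that no algorithm decides whether a polynomial
with coefficients in $\Z[T]$ has a zero in $\Q(T)$. Since $\pi$ is transcendental, $\Q(\pi)$ is
isomorphic to $\Q(T)$. It does not contain $\sqrt2$, and the square roots of the primes are
independent over it. Signs in $\Q(\pi)$ are computable, so $R_f$ can be computed as before.
\hfill{$\Box$}
\medskip

One polygon can also serve for many fields at once. If $f$ has rational coefficients, carry out
Section \ref{constr} over $\Q$, taking for $\theta_i$ a rational multiple of $\pi^i$. The
$\theta_i$ are then independent over every real number field $F$. The proofs above apply to this
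same polygon whenever $\sqrt2\notin F$. It has an $F$-tiling exactly for those $F$ in which $f$
has a zero.

For example, $f=x^2-3$ gives a polygon which cannot be tiled with squares but has a
$\Q(\sqrt3)$-tiling. For this polygon the linear conditions $\Lambda=L$ on $\V$ and all the
inequalities (N1) can be satisfied over $\R$. The obstruction to tiling it with squares is purely
arithmetic.

\begin{thebibliography}{99}
\bibitem{BSST} R. L. Brooks, C. A. B. Smith, A. H. Stone, W. T. Tutte, The dissection of
rectangles into squares, {\em Duke Math. J.} {\bf 7} (1940), 312--340.

\bibitem{CdV} Y. Colin de Verdi\`ere, R\'eseaux \'electriques planaires I,
{\em Comment. Math. Helv.} {\bf 69} (1994), 351--374.

\bibitem{CGV} Y. Colin de Verdi\`ere, I. Gitler, D. Vertigan, R\'eseaux \'electriques planaires
II, {\em Comment. Math. Helv.} {\bf 71} (1996), 144--167.

\bibitem{CIM} E. B. Curtis, D. Ingerman, J. A. Morrow, Circular planar graphs and resistor
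networks, {\em Linear Algebra Appl.} {\bf 283} (1998), 115--150.

\bibitem{Dehn} M. Dehn, \"Uber Zerlegung von Rechtecken in Rechtecke, {\em Math. Ann.}
{\bf 57} (1903), 314--332.

\bibitem{Den} J. Denef, The Diophantine problem for polynomial rings and fields of rational
functions, {\em Trans. Amer. Math. Soc.} {\bf 242} (1978), 391--399.

\bibitem{GK} F. R. Gantmacher, M. G. Krein, {\em Oscillation matrices and kernels and small
vibrations of mechanical systems}, revised edition, AMS Chelsea, 2002.

\bibitem{KeKi} K. Keating, J. L. King, Signed tilings with squares, {\em J. Combin. Theory
Ser. A} {\bf 85} (1999), 83--91.

\bibitem{K} R. Kenyon, A note on tiling with integer-sided rectangles, {\em J. Combin. Theory
Ser. A} {\bf 74} (1996), 321--332; arXiv:math/9411216.

\bibitem{Ksq} R. Kenyon, Tiling with squares and square-tileable surfaces, preprint, ENS Lyon,
1993.

\bibitem{Kdir} R. Kenyon, Tilings and discrete Dirichlet problems, {\em Israel J. Math.}
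{\bf 105} (1998), 61--84.

\bibitem{Mn} N. E. Mn\"ev, The universality theorems on the classification problem of
configuration varieties and convex polytopes varieties, in {\em Topology and Geometry, Rohlin
Seminar}, Lecture Notes in Math. {\bf 1346}, Springer, 1988, 527--543.

\bibitem{PS} M. Prasolov, M. Skopenkov, Tiling by rectangles and alternating current,
{\em J. Combin. Theory Ser. A} {\bf 118} (2011), 920--937.

\bibitem{Tut} W. T. Tutte, How to draw a graph, {\em Proc. London Math. Soc.} {\bf 13} (1963),
743--767.

\bibitem{Wag} S. Wagon, Fourteen proofs of a result about tiling a rectangle, {\em Amer. Math.
Monthly} {\bf 94} (1987), 601--617.
\end{thebibliography}

\end{document}
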